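\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}

\title{Sublattices, Mirror Curves\\ and Large $N$ Duality for General Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Gopakumar--Ooguri--Vafa duality, in its B-model form, for every lens space $L(p,q)$, every flat connection and all genera. Namely, the $1/N$ expansion of ${\rm U}(N)$ Chern--Simons theory is given by topological recursion on the mirror curve of the toric threefold obtained from $T^*L(p,q)$ by geometric transition. This was known for $q\equiv\pm1 \bmod p$ and had been reported to fail otherwise. The curve is described by a sublattice of index $p$ attached to the ${\rm SL}(2,\mathbb{Z})$ gluing map.

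\medskip\noindent
\emph{Key words:} Chern--Simons theory; lens spaces; large $N$ duality; mirror curve; topological recursion

\noindent
\emph{Mathematics Subject Classification:} 81T45; 14J33; 57K31
\end{abstract}

\section{Introduction}

{\bf Large $\boldsymbol{N}$ duality.} According to Gopakumar and Vafa \cite{GV}, the $1/N$ expansion of ${\rm U}(N)$ Chern--Simons theory on $S^3$ is the genus expansion of the topological string on the resolved conifold. Ooguri and Vafa \cite{OV} extended this to knots. A basic question is whether the duality holds for other three-manifolds.

The first candidates are the lens spaces $L(p,q)=S^3/\mathbb{Z}_p$. A flat connection on $L(p,q)$ is a decomposition $N=N_0+\dots+N_{p-1}$, so the expansion around it depends on $p$ 't~Hooft parameters. Shrinking the zero section of $T^*L(p,q)$ and resolving the singularity, one gets a toric Calabi--Yau threefold with $p$ K\"ahler parameters. Its B-model amplitudes are defined by topological recursion on the mirror curve \cite{BKMP}, and near the large radius point they generate the Gromov--Witten invariants \cite{EO15,FLZ}. The duality asserts that near another point of the moduli space the same recursion gives the Chern--Simons invariants.

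For $L(p,1)$ this form of the duality was proposed in \cite{AKMV}, using the matrix integral of \cite{M}. The planar limit was found in \cite{HOY,HY}, and higher genera follow from loop equations \cite{BEO}. The trivial connection on Seifert manifolds was studied in \cite{BE,GLM}, and the duality for quotients by subgroups of ${\rm SU}(2)$ in \cite{BB}. For recent work on torus knots in lens spaces see \cite{BDPV}.

{\bf General lens spaces.} The case of arbitrary $q$ was taken up by Brini, Griguolo, Seminara and Tanzini \cite{BGST}. They found the matrix integral and the toric threefold, and concluded that the duality in a fixed flat background fails for $q>1$. To our knowledge, no string dual of a general lens space has been found since.

We prove that, contrary to this conclusion, the duality holds for all $p$ and $q$, and with the expected threefold. Theorem~\ref{Th:open} treats the Wilson loops along the core of a solid torus, in any nonzero framing parameter. Theorem~\ref{Th:closed} treats the free energies. We also obtain that the series of all genera converge in one polydisc.

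{\bf Twist and sublattice.} The sublattice that we use also appears in the work of Bershtein and Gonin \cite{BG}. They consider the algebra of $\mathsf{q}$-difference operators, whose basis is labelled by $\mathbb{Z}^2$, and show that the twist of its Fock module by $\sigma\in{\rm SL}(2,\mathbb{Z})$ can be replaced by a restriction. One passes from $\mathsf{q}$ to a root $\mathsf{q}^{1/p}$ and restricts to a sublattice of index $p$ that has two bases related by $\sigma$. A lens space consists of two solid tori glued by such a $\sigma$. The corresponding sublattice is
\begin{equation}\label{eq:Lambda}
\Lambda=\{(i,j)\in\mathbb{Z}^2 \mid i\equiv qj \bmod p\},
\end{equation}
with the bases $(p,0)$, $(q,1)$ and $(1,f)$, $(0,p)$, where $qf\equiv1 \bmod p$.

One can see $\Lambda$ in the partition function. Let $g_s$ be the string coupling, $\e=g_s/p$ and $\zeta=e^{2\pi\ii/p}$. Up to a common factor, the contributions of the flat connections are the coefficients of the polynomial in $s_0,\dots,s_{p-1}$
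\[
\det\Big(\sum_{a}s_a\Phi_a(\rho_i,\rho_j)\Big)_{i,j=1}^N,\qquad \Phi_a(m,n)=e^{\e mn}\zeta^{a(m+qn)},
\]
where $\rho$ is the Weyl vector (see Definition~\ref{def:Z}). Let $U$ act either by the shift of $m$ or by multiplication by $e^{\e n}$. Let $V$ act either by multiplication by $e^{\e m}$ or by the shift of $n$. On $\Phi_a$ the two actions of $U$ differ by $\zeta^a$, and the two actions of $V$ differ by $\zeta^{-qa}$. So $U^iV^j$ is intertwined by all the $\Phi_a$ exactly when $(i,j)\in\Lambda$.

The large $N$ curve lies in the torus whose character lattice is $\Lambda$. The curve turns out to be
\begin{equation}\label{eq:curve}
H_c(U,V):=c_0(1+U^pV^p)-U^p-V^p+\sum_{j=1}^{p-1}c_jU^{[qj]}V^j=0,
\end{equation}
where $[qj]\in\{1,\dots,p-1\}$ is the residue of $qj$ modulo $p$. This is the mirror curve of the threefold.

\begin{Example}
For $q=1$ put $X=UV$, $Y=V^p$. Then \eqref{eq:curve} becomes
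\[
Y+X^pY^{-1}=c_0(1+X^p)+c_1X+\dots+c_{p-1}X^{p-1}.
\]
This is the hyperelliptic curve of \cite{HY}.
\end{Example}

\begin{Example}
The first new case is $L(5,2)$. The curve is
\[
c_0(1+U^5V^5)-U^5-V^5+c_1U^2V+c_2U^4V^2+c_3UV^3+c_4U^3V^4=0.
\]
It has genus $4$. Its canonical map is given by the last four monomials. Their ratios generate $\Lambda$, so the curve is not hyperelliptic.
\end{Example}

In general the curve consists of two spheres joined by $p$ necks. The exponentiated eigenvalue of the matrix integral (with $f=1$ in Proposition~\ref{prop:matrix}) is a coordinate on each sphere. On the $a$th neck the two coordinates differ by the factor $\zeta^{(q-1)a}$, so they glue to a function of degree two only for $q\equiv1$. We believe that this is the source of the disagreement with \cite{BGST}. Our proof does not use results of that paper.

A similar gluing of two spheres along a single cut appears for torus knots in $S^3$ \cite{BEM}. The passage between Schwinger--Dyson equations and topological recursion follows the ideas of \cite{BEO,EO}.

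{\bf Discussion of the scope.} As for $q=1$, the Chern--Simons and Gromov--Witten series are expansions at different points of the moduli space, and they are not equal term by term (see Remark~\ref{rem:GW}). Our statements concern the coefficients of the $1/N$ expansion, not its resummation. We do not treat non-abelian quotients of $S^3$.

{\bf Plan of the paper.}

In Section~\ref{S:CS} we define the Chern--Simons invariants and their genus expansion.

In Section~\ref{S:curve} we describe the mirror curve and recall topological recursion.

In Section~\ref{S:answers} we state the duality.

In Section~\ref{S:forms} we prove three lemmas on differential forms on the curve.

In Section~\ref{S:SD} we show that both sides solve the same Schwinger--Dyson equations, and deduce Theorem~\ref{Th:open}.

In Section~\ref{S:free} we prove Theorem~\ref{Th:closed}.

In Appendix~\ref{App} we verify the variational formula used in Section~\ref{S:free}.

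\section{Chern--Simons invariants of lens spaces}\label{S:CS}

Throughout, $p\geqslant1$ and $q$ are coprime, $\zeta^y=e^{2\pi\ii y/p}$, and the indices $a,b$ run over $0,\dots,p-1$.

\subsection{Contribution of a flat connection}

Let $\kappa$ be the shifted level, $g_s=2\pi\ii/\kappa$, $\e=g_s/p$ and $\rho=\big(\frac{N-1}{2},\dots,\frac{1-N}{2}\big)$. Glue two solid tori by $\sigma=\left(\begin{smallmatrix}q&*\\ p&f\end{smallmatrix}\right)\in{\rm SL}(2,\mathbb{Z})$. By \cite{HT,J}, the matrix element of $\sigma$ between the shifted weights $\rho$ and $\mu$ equals, up to a factor independent of $\mu$,
\[
e^{\e f|\mu|^2/2}\sum_{\nu \bmod p}e^{\pi\ii\kappa q|\nu|^2/p}\sum_{w\in S_N}\sgn(w)\,\zeta^{(\nu,\,q\rho-w\mu)}e^{-\e(\rho,w\mu)}.
\]
Here $\nu$ lies in the root lattice for ${\rm SU}(N)$ and in $\mathbb{Z}^N$ for ${\rm U}(N)$. The factor $e^{\pi\ii\kappa q|\nu|^2/p}$ comes from the classical action of the flat connection with holonomy $\operatorname{diag}(\zeta^{\nu_i})$. We drop it, collect the terms of one flat connection, and replace $\mu$ by the dual weight. This gives the following standard definition, in which we allow any $f\in\mathbb{C}^*$.

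\begin{Definition}\label{def:Z}
Let $N=N_0+\dots+N_{p-1}$, let $\lambda$ be a partition with at most $N$ rows, and $\mu=\lambda+\rho$. Put
\[
Z(\lambda)=e^{\frac{\e}{2}\left(f|\mu|^2+f^{-1}|\rho|^2\right)}\sum_{\nu}\sum_{w\in S_N}\sgn(w)\,\zeta^{(\nu,\,q\rho+w\mu)}e^{\e(\rho,w\mu)},
\]
where $\nu$ runs over the vectors with exactly $N_a$ entries equal to $a$ for each $a$.
\end{Definition}

\begin{Remark}\label{rem:norm}
For an integer $f$ with $qf\equiv1 \bmod p$, the ratio $Z(\lambda)/Z(\varnothing)$ is the Wilson loop of color $\lambda$ along the core of a solid torus. The shift $f\mapsto f+p$ changes its framing by one. The factor $e^{\e|\rho|^2/2f}$ is only a normalization, of the same form as the framing anomaly of the manifold.
\end{Remark}

\subsection{Matrix integral}

Let $\mathbb{E}$ be the Gaussian average over independent variables $x_1,\dots,x_N$ of variance $f\e$. We apply it to power series in the $x_i$ and obtain power series in $\e$. Fix one vector $\nu$ as in Definition~\ref{def:Z} and put
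\[
\xi_i=x_i+\frac{2\pi\ii\nu_i}{p},\qquad \xi_i'=\frac{x_i}{f}+\frac{2\pi\ii q\nu_i}{p},\qquad \Delta=\prod_{i<j}4\sinh\frac{\xi_i-\xi_j}{2}\sinh\frac{\xi'_i-\xi'_j}{2}.
\]

\begin{Proposition}[cf.\ \cite{BEM,BGST,M}]\label{prop:matrix}
$Z(\lambda)=\mathbb{E}\big[s_\lambda(e^{\xi_1},\dots,e^{\xi_N})\Delta\big]\big/\prod_aN_a!$.
\end{Proposition}

\begin{proof}
By Weyl's formulas, $s_\lambda\Delta=\sum_{w_1,w_2}\sgn(w_1w_2)e^{(\xi,w_1\mu)+(\xi',w_2\rho)}$. The average of the exponential is $\zeta^{(\nu,\,w_1\mu+qw_2\rho)}e^{f\e|w_1\mu+w_2\rho/f|^2/2}$. With the sign, this is the term of $Z(\lambda)$ indexed by $w_2^{-1}\nu$ and $w_2^{-1}w_1$. Each term arises $\prod_aN_a!$ times.
\end{proof}

Define $R_{ab}(x)$ near $x=0$ by $R_{ab}(0)=0$ and $R'_{ab}=K^{(1)}_{ab}+K^{(2)}_{ab}$, where
\begin{equation}\label{eq:K}
K^{(1)}_{ab}(x)=\frac12\coth\Big(\frac x2+\frac{\pi\ii(a-b)}{p}\Big)-\frac{\delta_{ab}}{x},\qquad
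K^{(2)}_{ab}(x)=\frac1{2f}\coth\Big(\frac x{2f}+\frac{\pi\ii q(a-b)}{p}\Big)-\frac{\delta_{ab}}{x}.
\end{equation}
These functions are holomorphic at $0$ because $\gcd(p,q)=1$, and $R_{ab}(x)=R_{ba}(-x)$. Put $L_{ab}=\log\big({-}4\sin\frac{\pi(a-b)}{p}\sin\frac{\pi q(a-b)}{p}\big)$ for $a<b$. Then
\begin{equation}\label{eq:Delta}
\Delta=e^{S}\prod_{a<b}e^{N_aN_bL_{ab}}\prod_{i<j,\ \nu_i=\nu_j}\frac{(x_i-x_j)^2}{f},\qquad S=\frac12\sum_{i,j}R_{\nu_i\nu_j}(x_i-x_j).
\end{equation}
So we are averaging over $p$ independent Gaussian Hermitian matrices of sizes $N_a$. Let $Z^{\rm pert}$ be the normalized average of $e^S$ over these matrices, and let $G$ be the Barnes function. Then
\begin{equation}\label{eq:Zpert}
\e^{N/2}Z(\varnothing)=Z^{\rm pert}\prod_{a<b}e^{N_aN_bL_{ab}}\prod_a\e^{N_a^2/2}G(N_a+1).
\end{equation}

\subsection{Genus expansion}

Put $\langle\varphi\rangle=\mathbb{E}[\varphi\Delta]/\mathbb{E}[\Delta]$, and denote the joint cumulants by $\langle\varphi_1,\dots,\varphi_n\rangle_c$. For $\alpha=(a,k)$ with $k\geqslant0$ put $T_\alpha=\sum_{\nu_i=a}x_i^k$. The 't~Hooft parameters are $t_a=\e N_a$, and $t=(t_0,\dots,t_{p-1})$.

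\begin{Lemma}\label{lemma:genus}
There are unique $F_g^{\rm pert},\,M_g(\alpha_1,\dots,\alpha_n)\in\mathbb{C}[[t]]$ such that for all $N_0,\dots,N_{p-1}$
\[
\log Z^{\rm pert}=\sum_{g\geqslant0}\e^{2g-2}F_g^{\rm pert},\qquad
\langle T_{\alpha_1},\dots,T_{\alpha_n}\rangle_c=\sum_{g\geqslant0}\e^{2g-2+n}M_g(\alpha_1,\dots,\alpha_n).
\]
If $\alpha_i=(a_i,k_i)$, then every monomial of $M_g(\alpha_1,\dots,\alpha_n)$ has degree at least $\wt/2$, where
\begin{equation}\label{eq:wt}
\wt=k_1+\dots+k_n+2(2-2g-n).
\end{equation}
\end{Lemma}

\begin{proof}
The series $S$ is a linear combination of products $T_{a,k}T_{b,l}$ with $k+l\geqslant1$, with coefficients independent of the $N_a$. Apply Wick's theorem. A term of order $m$ in $S$ is a sum over ribbon graphs with $n+2m$ vertices; a vertex of valence $0$ counts as a sphere with one face. A graph contributes to the cumulant, or to the logarithm if $n=0$, when it becomes connected after the two vertices of each factor $S$ are joined.

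Suppose that it has $e$ edges, $d$ faces, $c$ components and total genus $g'$. It contributes $\e^{e-d}$ times a monomial of degree $d$ in $t$. By Euler's formula, $e-d=2g-2+n$ with $g=g'+m-c+1\geqslant0$. Also $2e\geqslant m+\sum k_i$. This bounds the number of graphs with given $g$, $d$, and gives $2d\geqslant\wt$. Uniqueness holds because a polynomial in the $N_a$ is determined by its values.
\end{proof}

The operator $\operatorname{tr}\mathcal{U}^k=\sum_ie^{k\xi_i}=\sum_{a,l}\zeta^{ak}k^lT_{a,l}/l!$ is the Wilson loop colored by the $k$th power sum. By Lemma~\ref{lemma:genus},
\[
\langle\operatorname{tr}\mathcal{U}^{k_1},\dots,\operatorname{tr}\mathcal{U}^{k_n}\rangle_c=\sum_{g\geqslant0}\e^{2g-2+n}W_g(k_1,\dots,k_n),\qquad W_g(k_1,\dots,k_n)\in\mathbb{C}[[t]].
\]
As usual, the free energies are read off from \eqref{eq:Zpert} and the asymptotic series of $\log G$, omitting the additive constant and the term linear in $N$.

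\begin{Definition}\label{def:F}
The Chern--Simons free energies are
\begin{gather*}
F_0=\sum_a\Big(\frac12t_a^2\log t_a-\frac34t_a^2\Big)+\sum_{a<b}L_{ab}t_at_b+F_0^{\rm pert},\qquad F_1=-\frac1{12}\sum_a\log t_a+F_1^{\rm pert},\\
F_g=\frac{B_{2g}}{2g(2g-2)}\sum_at_a^{2-2g}+F_g^{\rm pert}\quad\text{for }g\geqslant2,
\end{gather*}
where $B_{2g}$ are the Bernoulli numbers.
\end{Definition}

Since $|\rho|^2=N(N^2-1)/12$, a change of $f$, or of the normalization in Remark~\ref{rem:norm}, adds a multiple of $(\sum t_a)^3$ to $F_0$ and a multiple of $\sum t_a$ to $F_1$. It does not affect $F_g$ for $g\geqslant2$.

\section{Mirror curve via a sublattice}\label{S:curve}

\subsection{Sublattice and geometric transition}

The manifold $T^*S^3$ is the quadric $z_1z_3+z_2z_4=1$, with the zero section $z_3=\bar z_1$, $z_4=\bar z_2$. The manifold $T^*L(p,q)$ is its quotient by $\operatorname{diag}(\zeta^q,\zeta,\zeta^{-q},\zeta^{-1})$. The singular quadric $z_1z_3+z_2z_4=0$ is toric. Its fan is the cone over the unit square at height $h=1$, and up to sign the $z_k$ are the characters $i$, $j$, $h-i$, $h-j$. Taking the quotient adds the vector $(q/p,1/p)$ to $\mathbb{Z}^2$, which gives the lattice $\frac1p\Lambda$.

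Thus the toric diagram of the transition is the square $[0,p]^2$ in the lattice \eqref{eq:Lambda}. Its lattice points are the four corners and the points $([qj],j)$ for $0<j<p$. The mirror curve is the zero set of a general polynomial with these exponents. It lies in the torus
\[
\operatorname{Hom}(\Lambda,\mathbb{C}^*)=(\mathbb{C}^*)^2/\mathbb{Z}_p,\qquad (U,V)\sim(\zeta U,\zeta^{-q}V).
\]
Rescaling $U$, $V$ and the polynomial brings it to the form \eqref{eq:curve}.

Let $\Cu_c$ be the closure of this curve in $(\mathbb{P}^1\times\mathbb{P}^1)/\mathbb{Z}_p$. We work near $c^*=(1,0,\dots,0)$, where $H_{c^*}=(1-U^p)(1-V^p)$. The curve $\Cu_{c^*}$ is the union of the two spheres $V=1$ and $U=1$. They meet at the $p$ nodes $(\zeta^a,1)\sim(1,\zeta^{qa})$. It avoids the four fixed points of $\mathbb{Z}_p$, and the action is free elsewhere.

\subsection{Sheets and necks}

Fix $f\in\mathbb{C}^*$. We use the following charts, in which $u$ and $v$ are small.
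\begin{itemize}\itemsep=0pt
\item Near the first sphere, $V=e^v$. The coordinates are $v$ and $X=Ue^{fv}\in\mathbb{P}^1$.
\item Near the second sphere, $U=e^u$. The coordinates are $u$ and $X'=Ve^{u/f}\in\mathbb{P}^1$.
\item Near the $a$th node, $(U,V)=(\zeta^ae^u,e^v)\sim(e^u,\zeta^{qa}e^v)$. The coordinates are $v$ and $x=u+fv$.
\end{itemize}
Near the $a$th node we have
\begin{equation}\label{eq:glue}
X=\zeta^ae^x,\qquad X'=\zeta^{qa}e^{x/f}.
\end{equation}
These are exactly the variables $e^{\xi_i}$ and $e^{\xi'_i}$ of the matrix integral.

Fix a small $r>0$, such that in particular the functions \eqref{eq:K} are holomorphic for $|x|<4r$. Let $\Sigma_1$ and $\Sigma_2$ be the $X$-sphere and the $X'$-sphere with the $p$ discs $|x|\leqslant r/4$ removed.

\begin{Proposition}\label{prop:necks}
For $c$ near $c^*$ the curve $\Cu_c$ is the union of two sheets and $p$ necks.
\begin{enumerate}\itemsep=0pt
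\item[$(i)$] The sheets are the graphs of holomorphic functions $v=v_1(X)$ on $\Sigma_1$ and $u=u_2(X')$ on $\Sigma_2$. They satisfy $v_1(0)+v_1(\infty)=u_2(0)+u_2(\infty)=0$.
\item[$(ii)$] The $a$th neck is the double cover of the disc $|x|<2r$ given by
\begin{equation}\label{eq:neck}
v=\varphi_a(x)+\psi_a(x)\sqrt{(x-\beta_a)^2-4\gamma_a^2}.
\end{equation}
Over $|x|>r/4$, the branch on which the root is close to $x$ lies on the first sheet, and the other branch lies on the second sheet.
\item[$(iii)$] The functions $v_1$, $u_2$, $\varphi_a$, $\psi_a$, $\beta_a$, $\gamma_a^2$ are holomorphic in $c$. At $c^*$ we have $\varphi_a=x/2f$ and $\psi_a=-1/2f$, and the others vanish.
\end{enumerate}
\end{Proposition}

\begin{proof}
Near $\overline{\Sigma}_1\times\{v=0\}$ the function $H_c/(1-U^p)$ is holomorphic, and it equals $1-e^{pv}$ for $c=c^*$. The implicit function theorem gives $v_1$. At $U=0$ and $U=\infty$ the equation reads $V^p=c_0$ and $V^p=c_0^{-1}$, so $v_1(0)+v_1(\infty)=0$. The second sheet is treated in the same way.

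In the box $|x|\leqslant2r$, $|v|\leqslant3r/|f|$ the function $H_{c^*}$ is $v(x-fv)$ times a unit. By the Weierstrass preparation theorem, $H_c$ is a unit times a monic quadratic polynomial in $v$. Applying the same theorem to its discriminant, we get \eqref{eq:neck}. These charts cover the compact curve $\Cu_{c^*}$, hence they cover all nearby curves.
\end{proof}

Let $\A_a$ and $\A'_a$ be the circles $|x|=r$ of the $a$th neck on the first and on the second sheet, both counterclockwise in $x$. Define the mirror map
\begin{equation}\label{eq:mirror}
t_a=\frac1{2\pi\ii}\oint_{\A_a}v\,dx.
\end{equation}

\begin{Proposition}\label{prop:mirror}
The map $c\mapsto t$ is biholomorphic near $c^*$. Moreover, $t_a/\gamma_a^2$ is holomorphic and equals $1/f$ at $c^*$.
\end{Proposition}

\begin{proof}
To first order in $c-c^*$,
\begin{equation}\label{eq:first}
v_1=\frac{(c_0-1)(1+X^p)+\sum_jc_jX^{[qj]}}{p(1-X^p)},\qquad t_a=-\frac1{p^2}\Big(2(c_0-1)+\sum_jc_j\zeta^{aqj}\Big).
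\end{equation}
So the Jacobian is a discrete Fourier matrix with rescaled columns, and it is invertible. For the second claim, expand the root in \eqref{eq:neck} as $(x-\beta_a)-2\gamma_a^2/(x-\beta_a)+O(\gamma_a^4)$.
\end{proof}

\begin{Remark}
Here is a quick test of the duality. To first order, $u_2$ is given by \eqref{eq:first} with $X$ replaced by $X'$ and the exponent $[qj]$ replaced by $j$. Decomposing into partial fractions, we get
\[
v_1=\sum_a\frac{t_a}2\,\frac{X+\zeta^a}{X-\zeta^a},\qquad u_2=\sum_a\frac{t_a}2\,\frac{X'+\zeta^{qa}}{X'-\zeta^{qa}}
\]
with the same $t_a$. These are the resolvents of the variables $e^{\xi_i}$ and $e^{\xi_i'}$ at $x_i=0$.
\end{Remark}

From now on we use $t$ as the parameter and assume $0<|t_a|<\delta$, with $\delta$ small. Then each neck is an annulus with a coordinate $z$ such that $x=\beta_a+\gamma_a(z+z^{-1})$; the root in \eqref{eq:neck} equals $\gamma_a(z-z^{-1})$. The curve is smooth of genus $p-1$, and the cycles $\A_a$ span a Lagrangian subspace of its homology.

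The form $dx$ extends to the whole curve, as $dX/X$ and $f\,dX'/X'$ on the sheets. Its zeros are the $2p$ points $z=\pm1$; they are simple and lie in $|x|<r/4$. We write $P\mapsto\bar P$ for the involution $z\mapsto z^{-1}$. The function $v(P)-v(\bar P)$ also has simple zeros at $z=\pm1$, and no other zeros.

\subsection{Topological recursion}

Put $\omega_{0,1}=v\,dx$ on the first sheet and on the necks. Let $\omega_{0,2}$ be the symmetric bidifferential on $\Cu_c$ with a double pole of biresidue $1$ on the diagonal, no other poles, and zero $\A$-periods. For $I=\{1,\dots,n\}$ put
\[
Q_{g,I}(P)=\omega_{g-1,n+2}(P,\bar P,P_I)+\sum_{h=0}^g\sum_{J\subset I}\omega_{h,1+|J|}(P,P_J)\,\omega_{g-h,1+n-|J|}(\bar P,P_{I\setminus J}),
\]
where terms of genus $-1$ are zero. Let $Q'_{g,I}$ be the same sum without the terms containing $\omega_{0,1}$. For $2g-1+n>0$ the recursion of \cite{EO} is
\begin{equation}\label{eq:TR}
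\omega_{g,n+1}(P_0,P_I)=\sum_{dx(o)=0}\Res_{P=o}\frac{\frac12\int_{\bar P}^P\omega_{0,2}(P_0,\cdot)}{\omega_{0,1}(P)-\omega_{0,1}(\bar P)}\,Q'_{g,I}(P).
\end{equation}
Let $\omega$ be a meromorphic form without residues, and let $\Omega$ be holomorphic near its poles. Put $\iota_\Omega\omega=\sum\Res\big(\int\Omega\big)\omega$, where the sum is over the poles of $\omega$. The B-model free energy of genus $g\geqslant2$ is $\omega_{g,0}=\frac{1}{2-2g}\iota_{\omega_{0,1}}\omega_{g,1}$.

We use four known facts. The first three are in \cite{BEO,EO}; their proofs need $x$ and $v$ only near the zeros of $dx$. For the last one see, e.g., \cite{IKT}.
\begin{enumerate}\itemsep=0pt
\item[(T1)] For $2g-2+n>0$ the form $\omega_{g,n}$ is symmetric. In each variable it has poles only at the zeros of $dx$, no residues, and zero $\A$-periods.
\item[(T2)] (Loop equations.) For all $g,n\geqslant0$, the expressions $\big(\omega_{g,n+1}(P,P_I)+\omega_{g,n+1}(\bar P,P_I)\big)/dx$ and $Q_{g,I}(P)/dx^2$ are holomorphic functions of $x$, as long as $P$ and $\bar P$ avoid the points $P_I$.
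\item[(T3)] (Dilaton equation.) $\iota_{\omega_{0,1}}\omega_{g,n+1}=(2-2g-n)\omega_{g,n}$ for $2g-2+n>0$.
\item[(T4)] The \emph{Gaussian curve} with parameter $\tau$ is the $z$-sphere with $x=z+z^{-1}$, $\omega_{0,1}=\tau z^{-1}dx$ and $\omega_{0,2}=dz\,dz'/(z-z')^2$. For this curve and $\iota=\iota_{dz/z}$,
\[
\iota\iota\iota\,\omega_{0,3}=\frac1\tau,\qquad \iota\,\omega_{1,1}=-\frac1{12\tau},\qquad \omega_{g,0}=\frac{B_{2g}}{2g(2g-2)}\tau^{2-2g}.
\]
\end{enumerate}

Let $\B_a$ be a chain that starts with weight $\frac12$ at each of the points $X=0,\infty$, runs through the $a$th neck avoiding $z=\pm1$, and ends with weight $\frac12$ at each of the points $X'=0,\infty$. For forms with no residues and zero $\A$-periods, the integral over $\B_a$ does not depend on the choice of the chain.

We write $\partial_a$ for the derivative in $t_a$ at fixed $x$, $X$, $X'$, and put $\Omega_a=\partial_a\omega_{0,1}$. On the necks $\Omega_a=-\partial_aH_c\,dx/\partial_vH_c$ is a Poincar\'e residue, so it is holomorphic there. On the sheets it equals $\partial_av_1\,dX/X$ and $-\partial_au_2\,dX'/X'$.

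\section{Statement of the duality}\label{S:answers}

Here we only formulate the results; they are proved in Sections~\ref{S:SD} and~\ref{S:free}. Let $p$, $q$ be coprime and $f\in\mathbb{C}^*$. Identify the 't~Hooft parameters with the periods \eqref{eq:mirror}. The number $\delta$ depends only on $p$, $q$ and $f$.

\begin{Theorem}\label{Th:open}
All the series $W_g(k_1,\dots,k_n)$ converge for $|t_a|<\delta$. For $g\geqslant0$ and $n\geqslant1$, the expansion of $\omega_{g,n}$ at $X_1=\dots=X_n=\infty$ is
\[
\omega_{g,n}=\sum_{k_1,\dots,k_n\geqslant1}W_g(k_1,\dots,k_n)\prod_{i=1}^n\frac{dX_i}{X_i^{k_i+1}}
+\delta_{g,0}\delta_{n,1}\frac{\sum_at_a}{2}\frac{dX_1}{X_1}+\delta_{g,0}\delta_{n,2}\frac{dX_1dX_2}{(X_1-X_2)^2}.
\]
\end{Theorem}

\begin{Theorem}\label{Th:closed}
All the series $F_g^{\rm pert}$ converge for $|t_a|<\delta$. For $g\geqslant2$ we have $F_g=\omega_{g,0}$. More generally, for $2g-2+n>0$,
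\begin{equation}\label{eq:closed}
\partial_{a_1}\cdots\partial_{a_n}F_g=\int_{\B_{a_1}}\cdots\int_{\B_{a_n}}\omega_{g,n}.
\end{equation}
\end{Theorem}

For $(g,n)=(0,3)$ and $(1,1)$, the right-hand side of \eqref{eq:closed} gives the Yukawa couplings and the derivatives of the genus one free energy of the B-model. So $F_0$ and $F_1$ agree with their B-model counterparts as well, up to the usual quadratic polynomial and constant.

\begin{Remark}\label{rem:GW}
Let $f$ be an integer with $qf\equiv1 \bmod p$. Then $X=UV^f$ and $Y=V^p$ are coordinates on $\operatorname{Hom}(\Lambda,\mathbb{C}^*)$, and $p\,\omega_{0,1}=\log Y\,dX/X$. Multiplying $\omega_{0,1}$ by $p$ multiplies $\omega_{g,n}$ by $p^{2-2g-n}$. Hence $\sum_g\e^{2g-2+n}\omega_{g,n}$ is the series of \cite{BKMP} with string coupling $g_s=p\e$, as the duality requires.

The recursion makes sense for any $c$ in a Zariski open set and any normalization of $\omega_{0,2}$. Take $f$ generic, take $c$ near the large radius point of a semi-projective toric resolution, and normalize $\omega_{0,2}$ on the cycles that vanish there. By the remodeling theorem \cite{EO15,FLZ}, one then obtains the open and closed Gromov--Witten potentials of this resolution, up to signs. So the Chern--Simons and Gromov--Witten series are related by analytic continuation in $c$ and a change of the normalization of $\omega_{0,2}$.
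\end{Remark}

\section{Forms on the mirror curve}\label{S:forms}

\subsection{Cauchy formula}

We call a form on $\Sigma_i$ \emph{balanced} if it is holomorphic apart from at most simple poles at $0$ and $\infty$, and its two residues are equal. By Proposition~\ref{prop:necks}$(i)$, the forms $\Omega_a$ are balanced on both sheets, and $\omega_{0,1}$ is balanced on the first. Where a neck meets the second sheet,
\begin{equation}\label{eq:second}
\omega_{0,1}=\frac{x\,dx}{f}-u_2\frac{dX'}{X'},
\end{equation}
and the last term is balanced.

Let $h=(h_a)$ be a tuple of functions holomorphic near $|x|=r$. Denote by $h_-$ the tuple of the negative parts of their Laurent series, and put
\[
(\K_ih)_a(x)=\sum_b\frac1{2\pi\ii}\oint_{|x'|=r}K^{(i)}_{ab}(x-x')h_b(x')\,dx',\qquad i=1,2.
\]
These functions are holomorphic for $|x|<2r$ and depend only on $h_-$.

\begin{Lemma}\label{lemma:Cauchy}
If a balanced form on $\Sigma_i$ equals $h_a\,dx$ on the $a$th neck, then $h=(1+\K_i)h_-$.
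\end{Lemma}

\begin{proof}
Let $\eta=\phi(X)\,dX/X$ be balanced on $\Sigma_1$. Apply the residue theorem to $\frac12\frac{X+X_1}{X-X_1}\eta(X_1)$. The residues at $0$ and $\infty$ cancel. So for $X$ outside the circles $\A_b$,
\[
\phi(X)=\sum_b\frac1{2\pi\ii}\oint_{\A_b}\frac12\,\frac{X+X_1}{X-X_1}\,\eta(X_1).
\]
By \eqref{eq:glue} the kernel is $\frac{\delta_{ab}}{x-x'}+K^{(1)}_{ab}(x-x')$. Its first term gives $h_-$ and its second term gives $\K_1h_-$. On $\Sigma_2$ we have $dX'/X'=dx/f$, and \eqref{eq:glue} produces $K^{(2)}_{ab}$ in the same way.
\end{proof}

This is the point where the sublattice is used: the two factors of $\Delta$ are the Cauchy kernels of the two sheets.

\subsection{Bilinear relation}

\begin{Lemma}\label{lemma:bilinear}
Let $\omega$ be a meromorphic form on $\Cu_c$ with no poles on the sheets, no residues and zero $\A$-periods. Then $\iota_{\Omega_a}\omega=\int_{\B_a}\omega$. If moreover $(\omega(P)+\omega(\bar P))/dx$ is holomorphic, then
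\begin{equation}\label{eq:bilinear}
\iota_{\omega_{0,1}}\omega=\sum_bt_b\int_{\B_b}\omega-\frac1{2f}\sum_b\frac1{2\pi\ii}\oint_{\A_b}x^2\omega.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\Psi_i$ be the primitive of $\omega$ on $\Sigma_i$ with $\Psi_i(0)+\Psi_i(\infty)=0$. The function $\Psi_1$ continues meromorphically through the $b$th neck, and arrives at the second sheet as $\Psi_2+\int_{\B_b}\omega$. So for $\Omega$ holomorphic on the necks,
\[
\iota_\Omega\omega=-\sum\Res\Psi_1\Omega=-\frac1{2\pi\ii}\sum_b\bigg(\oint_{\A_b}\Psi_1\Omega+\oint_{\A'_b}\Psi_2\Omega-\int_{\B_b}\omega\oint_{\A_b}\Omega\bigg).
\]
A balanced form contributes zero to the first two sums, by the residue theorem on $\Sigma_i$. For $\Omega=\Omega_a$ this proves the first claim. For $\Omega=\omega_{0,1}$ we also have the term $x\,dx/f$ of \eqref{eq:second}. It gives
\[
-\oint_{\A'_b}\Psi_2\frac{x\,dx}f=\oint_{\A'_b}\frac{x^2}{2f}\omega=-\oint_{\A_b}\frac{x^2}{2f}\omega.\qedhere
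\]
\end{proof}

\subsection{Degeneration}

Fix $\tau\in(\mathbb{C}^*)^p$, put $t=s^2\tau$ and let $s\to0$. We need only the leading behavior; for topological recursion near conifold points see also \cite{CCFZ}.

\begin{Lemma}\label{lemma:degen}
Let $z$ and $z'$ be the coordinates on the $a$th and $b$th necks. Uniformly on compact subsets of $\mathbb{C}^*$ we have $x=O(s)$ and
\[
\omega_{0,1}=s^2\tau_a\frac{d(z+z^{-1})}{z}+O(s^3),\qquad \Omega_b=\delta_{ab}\frac{dz}z+O(s),\qquad \omega_{0,2}=\delta_{ab}\frac{dz\,dz'}{(z-z')^2}+O(s).
\]
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:mirror}, $c-c^*=O(s^2)$ and $\gamma_a^2=fs^2\tau_a+O(s^4)$. So $x=O(s)$, and \eqref{eq:neck} gives $v=\gamma_a/(fz)+O(s^2)$. The formula for $\omega_{0,1}$ follows.

On the two circles $|x|=r$, the value $|z|$ is comparable with $|s|^{-1}$ and $|s|$, and $dz/z$ is comparable with $dx$. The function $\Omega_b/(dz/z)$ is holomorphic between these circles and is bounded on them uniformly in $s$. The constant term of its Laurent series in $z$ is $\delta_{ab}$. The Cauchy estimates give the second formula.

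Fix $L>1$ and $z'$ with $L^{-1}\leqslant|z'|\leqslant L$, and put $\eta=\omega_{0,2}(\cdot,z')/dz'$. On the $a$th neck,
\[
\eta=\Big(\frac{\delta_{ab}\,z}{(z-z')^2}+\chi_a\Big)\frac{dz}{z}
\]
with $\chi_a$ holomorphic. Let $m$ be the maximum of all $|\chi_a|$ over $|x|\leqslant r$. Since $\eta$ has zero $\A$-periods, the negative part of $\eta/dx$ on the first sheet is
\[
\frac1{2\pi\ii}\oint_{|z|=2L}\Big(\frac1{x-x(z)}-\frac1x\Big)\eta.
\]
For $|x|=r$ this is at most $C|s|(1+m)$ in absolute value. The same bound holds on the second sheet, with the contour $|z|=1/2L$. By Lemma~\ref{lemma:Cauchy}, a bound of this form holds for $\eta/dx$ itself on all the circles $|x|=r$. On these circles $z/(z-z')^2=O(s)$, and the maximum $m$ is attained on one of them. Therefore $m\leqslant C'|s|(1+m)$, so $m=O(s)$.
\end{proof}

\begin{Corollary}\label{cor:degen}
For $2g-2+n>0$, the form $s^{2(2g-2+n)}\omega_{g,n}$ tends to the corresponding form for the disjoint union of the Gaussian curves with parameters $\tau_0,\dots,\tau_{p-1}$. The convergence is uniform on compact subsets of $\mathbb{C}^*\setminus\{\pm1\}$ in each variable.
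\end{Corollary}

\begin{proof}
Write the residues in \eqref{eq:TR} and in the definition of $\omega_{g,0}$ as integrals over small fixed circles around $z=\pm1$. Then use Lemma~\ref{lemma:degen} and induction.
\end{proof}

\section{Schwinger--Dyson equations}\label{S:SD}

\subsection{Equations for the matrix integral}

Write $R'_{ab}(x-x')=\sum_{l,m\geqslant0}R^{ab}_{lm}x^lx'^m$. In this section $I$ also stands for a list of labels $\alpha_j=(a_j,k_j)$, $1\leqslant j\leqslant n$. Put
\[
D_g(\alpha,\alpha';I)=M_{g-1}(\alpha,\alpha',I)+\sum_{h=0}^g\sum_{J\subset I}M_h(\alpha,J)M_{g-h}(\alpha',I\setminus J).
\]

\begin{Proposition}\label{prop:SD}
For all $g,n,k\geqslant0$ we have
\begin{gather}
M_g((a,0),I)=t_a\delta_{g,0}\delta_{n,0},\label{eq:SD0}\\
\begin{split}
\frac1fM_g((a,k+1),I)={}&\sum_{l+m=k-1}D_g((a,l),(a,m);I)+\sum_{b,l,m}R^{ab}_{lm}D_g((a,k+l),(b,m);I)\\
&+\sum_{j\colon a_j=a}k_jM_g((a,k+k_j-1),I\setminus j).
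\end{split}\label{eq:SD}
\end{gather}
\end{Proposition}

\begin{proof}
Equation \eqref{eq:SD0} says that $T_{a,0}$ is the constant $N_a$. Let $A=\exp\sum_jy_jT_{\alpha_j}$ with formal variables $y_j$. Apply $\mathbb{E}[x_i\varphi]=f\e\,\mathbb{E}[\partial_{x_i}\varphi]$ to $\varphi=x_i^kA\Delta$, and sum over the $i$ with $\nu_i=a$. By \eqref{eq:Delta} we get
\[
\frac{\langle T_{a,k+1}A\rangle}{f\e}=\Big\langle\Big(\sum_{l+m=k-1}T_{a,l}T_{a,m}+\sum_{b,l,m}R^{ab}_{lm}T_{a,k+l}T_{b,m}+\sum_{j\colon a_j=a}y_jk_jT_{a,k+k_j-1}\Big)A\Big\rangle.
\]
Divide by $\langle A\rangle$, take the coefficient of $y_1\cdots y_n$, and use Lemma~\ref{lemma:genus}.
\end{proof}

\subsection{Equations for the mirror curve}

Define
\[
\tilde M_g(\alpha_1,\dots,\alpha_n)=\frac1{(2\pi\ii)^n}\oint_{\A_{a_1}}\cdots\oint_{\A_{a_n}}x_1^{k_1}\cdots x_n^{k_n}\,\omega_{g,n}.
\]
For $\omega_{0,2}$ we use circles of different radii. Their order does not matter, since $\oint x^{k_1}d(x^{k_2})=0$. The functions $\tilde M_g$ are single-valued and holomorphic for $0<|t_a|<\delta$.

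\begin{Proposition}\label{prop:SDB}
The functions $\tilde M_g$ satisfy \eqref{eq:SD0} and \eqref{eq:SD}. The infinite sum converges locally uniformly in $t$.
\end{Proposition}

\begin{proof}
Equation \eqref{eq:SD0} follows from \eqref{eq:mirror} and the vanishing of the $\A$-periods of all other forms. The convergence follows from $\sum|R^{ab}_{lm}|r^{l+m}<\infty$.

For $J\subset I$, integrate $\omega_{h,1+|J|}(P,P_J)\prod_{j\in J}x_j^{k_j}/2\pi\ii$ in each $P_j$ over the circle $|x_j|=3r/2$ of the neck $a_j$ on the first sheet. Consider the result for $P$ in the region $|x|<3r/2$ of the necks. Let $\eta^{(1)}_{h,J}$ and $\eta^{(2)}_{h,J}$ be the tuples of its coefficients at $dx$ on the two sheets. By definition, the negative part of $\eta^{(1)}_{h,J}$ is
\[
\theta_{h,J}=\Big(\sum_{k\geqslant0}\tilde M_h((a,k),J)x^{-k-1}\Big)_a.
\]
By the first loop equation in (T2), the negative part of $\eta^{(2)}_{h,J}$ is $-\theta_{h,J}$.

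These tuples come from balanced forms on the sheets, with two exceptions. The first is $\eta^{(2)}_{0,\varnothing}$, which has the extra term $x/f$ by \eqref{eq:second}. The second is $\eta^{(1)}_{0,\{j\}}$. To continue it to $\Sigma_1$, we must pull the contour of $P_j$ across the double pole of $\omega_{0,2}$ at $P$. The residue gives the extra term $\phi_j=\big(\delta_{a,a_j}k_jx^{k_j-1}\big)_a$. So Lemma~\ref{lemma:Cauchy} yields
\begin{equation}\label{eq:eta}
\eta^{(1)}_{h,J}=(1+\K_1)\theta_{h,J}+\delta_{h,0}\sum_j\delta_{J,\{j\}}\phi_j,\qquad
\eta^{(2)}_{h,J}=-(1+\K_2)\theta_{h,J}+\delta_{h,0}\delta_{J,\varnothing}\frac xf.
\end{equation}

Next integrate $\omega_{g-1,n+2}(P,P',P_I)$ in $P_I$ in the same way, with $P$ on the first sheet and $P'$ on the second. The result is holomorphic on $\Sigma_1\times\Sigma_2$, also when the form is $\omega_{0,2}$. Apply Lemma~\ref{lemma:Cauchy} in both variables and (T2) in the second. The coefficient at $dx\,dx'$ is then
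\begin{equation}\label{eq:eta2}
-(1+\K_1)\otimes(1+\K_2)\Big(\sum_{k,l}\tilde M_{g-1}((a,k),(b,l),I)x^{-k-1}x'^{-l-1}\Big)_{a,b}.
\end{equation}

Let $\tilde D_g$ be formed from the $\tilde M_h$ in the same way as $D_g$ from the $M_h$. Put
\[
\mathcal{D}_{ab}(x,x')=\sum_{k,l}\tilde D_g((a,k),(b,l);I)x^{-k-1}x'^{-l-1}=\mathcal{D}_{ba}(x',x).
\]
By \eqref{eq:eta} and \eqref{eq:eta2}, the integral of $Q_{g,I}/dx^2$ in $P_I$ equals, on the $a$th neck,
\[
-\big((1+\K_1)\otimes(1+\K_2)\mathcal{D}\big)_{aa}(x,x)+\frac xf(\theta_{g,I})_a-\sum_j(\phi_j)_a(\theta_{g,I\setminus j})_a
\]
plus a function holomorphic for $|x|\leqslant r$. By the second loop equation in (T2), its negative part vanishes. The term with $\K_1\otimes\K_2$ is holomorphic. By the symmetry of $\mathcal{D}$ we may replace $\K_1\otimes1$ by $1\otimes\K_1$. Hence
\[
\Big(\frac xf(\theta_{g,I})_a\Big)_-=\Big(\mathcal{D}_{aa}(x,x)+\big(1\otimes(\K_1+\K_2)\mathcal{D}\big)_{aa}(x,x)+\sum_j(\phi_j)_a(\theta_{g,I\setminus j})_a\Big)_-.
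\]
The kernel of $\K_1+\K_2$ is $R'_{ab}(x-x')$. So the coefficient of $x^{-k-1}$ in this identity is \eqref{eq:SD}.
\end{proof}

\subsection{Uniqueness of the solution}

\begin{Lemma}\label{lemma:unique}
Let $t=s^2\tau$. Equations \eqref{eq:SD0}, \eqref{eq:SD} have at most one solution $M_g(\alpha_1,\dots,\alpha_n)\in\mathbb{C}((s))$ that is symmetric in the $\alpha_i$ and has order in $s$ at least \eqref{eq:wt}.
\end{Lemma}

\begin{proof}
Suppose that $M$ and $M'$ are different solutions. Let $e\geqslant0$ be the minimum of $\operatorname{ord}_s(M-M')-\wt$ over all entries. Among the entries attaining it, choose one with the smallest $\sum k_i$, and let $w$ be its weight. By \eqref{eq:SD0} it is the left-hand side of an equation \eqref{eq:SD}.

Subtract the equations for $M$ and $M'$. Each term of the first and third sums has total weight $w$, and its factors have smaller $\sum k_i$. So these sums contribute order greater than $w+e$. The terms of the second sum have total weight $w+l+m+1$, so they also contribute order greater than $w+e$. This is a contradiction.
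\end{proof}

\begin{Proposition}\label{prop:moments}
The series $M_g(\alpha_1,\dots,\alpha_n)$ converges for $|t_a|<\delta$ and is equal to $\tilde M_g(\alpha_1,\dots,\alpha_n)$.
\end{Proposition}

\begin{proof}
Put $t=s^2\tau$ with $\tau\in(\mathbb{C}^*)^p$. In the definition of $\tilde M_g$, move the contours to fixed circles $|z|=\mathrm{const}>1$. Lemma~\ref{lemma:degen} and Corollary~\ref{cor:degen} give $\tilde M_g=O(s^{\wt})$. So $\tilde M_g$ is a Laurent series in $s$ of order at least $\wt$. By Proposition~\ref{prop:SDB} these series solve \eqref{eq:SD0}, \eqref{eq:SD}; uniform convergence allows us to take Laurent coefficients term by term. The same holds for $M_g$ by Lemma~\ref{lemma:genus} and Proposition~\ref{prop:SD}. By Lemma~\ref{lemma:unique} the two families coincide for every $\tau$.

Now expand $\tilde M_g$ in a Laurent series on the domain $0<|t_a|<\delta$. We have shown that each of its homogeneous components equals that of $M_g$. Hence this Laurent series is $M_g$.
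\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:open}]
On $\A_a$ we have $X^k=\sum_l\zeta^{ak}k^lx^l/l!$. So Proposition~\ref{prop:moments} gives
\[
W_g(k_1,\dots,k_n)=\frac1{(2\pi\ii)^n}\oint_{\sum\A_a}\cdots\oint_{\sum\A_a}X_1^{k_1}\cdots X_n^{k_n}\,\omega_{g,n}.
\]
The sums over $l$ converge uniformly on each torus $|t_a|=\delta'<\delta$, hence on the polydisc that it bounds. This proves the convergence of $W_g$.

For $(g,n)=(0,2)$ subtract $dX_1dX_2/(X_1-X_2)^2$, whose integral is zero. Since $k_i\geqslant1$, the only poles of the integrand on the first sheet are now at $X_i=\infty$. Moving the contours there identifies $W_g$ with the required coefficients. Finally, $\sum_at_a=v_1(\infty)-v_1(0)=2v_1(\infty)$, which gives the extra term for $(g,n)=(0,1)$.
\end{proof}

\section{Free energies}\label{S:free}

In this section we show that the two sides of \eqref{eq:closed} satisfy the same Euler equation and have the same leading term. Put $E=\sum_at_a\partial_a$ and $\chi=2g-2+n$.

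\begin{Proposition}\label{prop:Euler}
The series $F_g^{\rm pert}$ converge for $|t_a|<\delta$. For $\chi>0$, each side $\mathcal{F}$ of \eqref{eq:closed} satisfies
\begin{equation}\label{eq:Euler}
(\chi+E)\mathcal{F}=\frac1{2f}\,\partial_{a_1}\cdots\partial_{a_n}\sum_bM_g((b,2)).
\end{equation}
\end{Proposition}

\begin{proof}
For the Gaussian average, $\e\partial_\e\mathbb{E}[\varphi]=\mathbb{E}\big[\big(\sum x_i^2/2f\e-N/2\big)\varphi\big]$. So at fixed $N_a$,
\[
\e\partial_\e\log\big(\e^{N/2}Z(\varnothing)\big)=\frac1{2f\e}\sum_b\langle T_{b,2}\rangle.
\]
By \eqref{eq:Zpert} and Lemma~\ref{lemma:genus} this means
\[
(2g-2+E)F_g^{\rm pert}+\frac{\delta_{g,0}}2\sum_at_a^2=\frac1{2f}\sum_bM_g((b,2)).
\]
The convergence of $F_g^{\rm pert}$ now follows from Proposition~\ref{prop:moments}. By Definition~\ref{def:F}, the left-hand side equals $(2g-2+E)F_g+\frac p{12}\delta_{g,1}$. Differentiating $n$ times, we get \eqref{eq:Euler} for the left-hand side of \eqref{eq:closed}.

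Let $\mathcal{F}$ be the right-hand side of \eqref{eq:closed}, and let $\omega=\int_{\B_{a_1}}\cdots\int_{\B_{a_n}}\omega_{g,n+1}$, a form in the remaining variable. By (T3), $\iota_{\omega_{0,1}}\omega=-\chi\mathcal{F}$. By Proposition~\ref{prop:var}, $\int_{\B_b}\omega=\partial_b\mathcal{F}$ and $\omega=\partial_{a_1}\cdots\partial_{a_n}\omega_{g,1}$. Substitute this into \eqref{eq:bilinear} and use Proposition~\ref{prop:moments}. The result is \eqref{eq:Euler}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:closed}]
By Proposition~\ref{prop:var} it suffices to consider $(g,n)=(0,3)$, $(1,1)$, and $(g,0)$ with $g\geqslant2$. Put $t=s^2\tau$ and multiply both sides of \eqref{eq:closed} by $s^{2\chi}$. By Proposition~\ref{prop:Euler} their difference does not depend on $s$. So it remains to compare the limits as $s\to0$.

Since $F_g^{\rm pert}$ is holomorphic at $0$, Definition~\ref{def:F} shows that in the three cases the left-hand side tends to
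\[
\frac{\delta_{a_1a_2}\delta_{a_1a_3}}{\tau_{a_1}},\qquad -\frac1{12\tau_{a_1}},\qquad \frac{B_{2g}}{2g(2g-2)}\sum_a\tau_a^{2-2g}.
\]
By Lemma~\ref{lemma:bilinear}, the right-hand side is $s^{2\chi}\iota_{\Omega_{a_1}}\cdots\iota_{\Omega_{a_n}}\omega_{g,n}$. By Lemma~\ref{lemma:degen}, Corollary~\ref{cor:degen} and (T4), it has the same limits.
\end{proof}

\appendix
\section{Variational formula}\label{App}

The following formula is due to Eynard and Orantin \cite{EO} for algebraic spectral curves. We include a proof because our $x$ and $v$ are multivalued.

\begin{Proposition}\label{prop:var}
We have $\partial_a\omega_{g,n}=\int_{\B_a}\omega_{g,n+1}$ for $n\geqslant1$, and also for $n=0$, $g\geqslant2$.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lemma:bilinear} to $\omega_{0,2}(P,\cdot)$, with $P$ in the region $|x|<r/4$ of a neck. This gives $\Omega_a(P)=\int_{\B_a}\omega_{0,2}(P,\cdot)$. By analytic continuation we obtain the case $(g,n)=(0,1)$.

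For the other cases with $n\geqslant1$ we use induction on $2g+n$. Let $\Theta(P)$ be the difference of the two sides as a form in the first variable, the other points being generic. It is meromorphic on $\Cu_c$, has zero $\A$-periods, and can have poles only at the zeros of $dx$. For $\omega_{0,2}$ there is no pole on the diagonal, since the singular part $dx_1dx_2/(x_1-x_2)^2$ does not depend on $t$.

Near a zero of $dx$, apply $\partial_a$ to the loop equations (T2) for $\omega_{g,n}$. Also apply $\int_{\B_a}$, in the last variable, to those for $\omega_{g,n+1}$. Both operations preserve holomorphy in $x$, and both act on the quadratic terms by the Leibniz rule. Subtract the results and use the induction hypothesis. We find that
\[
\frac{\Theta(P)+\Theta(\bar P)}{dx}\qquad\text{and}\qquad\frac{v(\bar P)\Theta(P)+v(P)\Theta(\bar P)}{dx}
\]
are holomorphic. Hence so is $(v(P)-v(\bar P))\Theta(P)/dx$. Both $v(P)-v(\bar P)$ and $dx$ have a simple zero, so $\Theta$ has no pole. A holomorphic form with zero $\A$-periods vanishes.

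For $n=0$, write the residues in $(2-2g)\omega_{g,0}=\iota_{\omega_{0,1}}\omega_{g,1}$ as integrals over contours with fixed projection to $x$, and differentiate. By the case $n=1$, Lemma~\ref{lemma:bilinear} and (T3),
\[
(2-2g)\partial_a\omega_{g,0}=\iota_{\Omega_a}\omega_{g,1}+\int_{\B_a}\iota_{\omega_{0,1}}\omega_{g,2}=\int_{\B_a}\omega_{g,1}+(1-2g)\int_{\B_a}\omega_{g,1}.\qedhere
\]
\end{proof}

\end{document}
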